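\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\id}{id}
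\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The nilpotence conjecture for complete intersections]{The nilpotence conjecture for very general complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every numerically trivial self-correspondence of a very general complete intersection in projective space is nilpotent, with no restriction on the dimension, the degrees or the characteristic. The same holds for sufficiently ample very general complete intersections in flag varieties, toric varieties and abelian varieties. The main step, which rests on a theorem of Bergman and Isaacs about finite groups acting on rings, is that nilpotency survives extension of the base field. We deduce the indecomposability of vanishing motives and a converse to Mumford's theorem on zero-cycles. As an application, we prove Orlov's conjecture on the Chow motives of Fourier--Mukai partners for all smooth complex complete intersections in projective space.
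\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A {\em self-correspondence} of a smooth projective variety $X$ of dimension $n$ is an element of the rational Chow group $\CH^n(X\times X)$. Under composition, self-correspondences form the endomorphism ring of the Chow motive $\fh(X)$; see \S\ref{sub:motives}. For any Chow motive $M$, the numerically trivial endomorphisms form a two-sided ideal $\cN(M)\subseteq\End(M)$. The quotient is a finite-dimensional semisimple algebra \cite{Jannsen92}, but the ideal itself is usually infinite-dimensional.

The {\em nilpotence conjecture} $N(M)$ predicts that every element of $\cN(M)$ is nilpotent. We write $N(X)$ when $M=\fh(X)$. This is the statement needed to lift projectors and isomorphisms from cohomology to Chow groups. It would follow from the conjectures of Bloch, Beilinson and Murre together with the standard conjectures \cite{Jannsen94}, from Voevodsky's smash-nilpotence conjecture \cite{Voevodsky}, or from the finite-dimensionality conjecture of Kimura and O'Sullivan \cite{Kimura,AK}. Kimura \cite[Prop.~7.5]{Kimura} proved it for finite-dimensional motives, and hence for motives of abelian type. We know of no other case in the literature. In particular, it was open for a very general surface of degree at least $5$ in $\bbP^3$.

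What we prove falls under three headings:
\begin{itemize}
\item[(i)] {\em Extension of the base field:} Nilpotency of the ideal $\cN(M)$ over one field implies the conjecture over all larger fields; see Theorem \ref{thm:ascent}.
\item[(ii)] {\em Complete intersections:} The conjecture holds for very general complete intersections, and for their powers in a range which grows with the degree; see Theorems \ref{thm:ci} and \ref{thm:powers}.
\item[(iii)] {\em Vanishing motives and zero-cycles:} The vanishing motive of such a variety is indecomposable, unless its cohomology consists of Hodge classes. As a result, holomorphic forms detect the families of zero-cycles which generate its Chow group; see Theorem \ref{thm:local} and Corollary \ref{cor:zero}.
\end{itemize}
Some consequences also hold for the special members of a family. The main one is Orlov's conjecture for {\em every} smooth complex complete intersection in projective space; see Theorem \ref{thm:orlov} and Corollary \ref{cor:orlov}.

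\subsection*{Statement of results}

\subsubsection*{Extension of the base field}
An ideal $I$ is called {\em nilpotent} if $I^e=0$ for some $e$.

\begin{theorem}\label{thm:ascent}
Let $M$ be a Chow motive over a field $k$ such that the ideal $\cN(M)$ is nilpotent.
\begin{itemize}
\item[(i)] The ideal $\cN(M_F)$ is nilpotent for every finitely generated extension $F/k$.
\item[(ii)] Let $\Omega/k$ be any field extension. Then $N(M')$ holds for every direct summand $M'$ of a finite direct sum of Tate twists of $M_\Omega$.
\end{itemize}
\end{theorem}

Nilpotency obviously descends from a field to its subfields. The theorem goes in the other direction. It is useful because a variety may carry very few cycles over a small field of definition.

\subsubsection*{Complete intersections}
Let $k$ be an algebraically closed field, $Z$ a connected smooth projective $k$-variety, and $L_1,\dots,L_c$ very ample line bundles on $Z$, with $n:=\dim Z-c\geq1$. Put $V:=\bigoplus_jH^0(Z,L_j)$. Given a field $\Omega\supseteq k$, we call the zero locus $X\subseteq Z_\Omega$ of a section $s\in V\otimes_k\Omega$ a {\em $k$-generic complete intersection} if the coordinates of $s$ in a basis of $V$ are algebraically independent over $k$. Such an $X$ is smooth and geometrically connected by Bertini's theorem.

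A complex variety $Z$, together with the $L_j$ and finitely many cycles on its powers, is defined over a countable algebraically closed field $k\subset\bbC$. The sections which are not $k$-generic lie on countably many hypersurfaces. Hence the results below apply to {\em very general} complex complete intersections.

\begin{theorem}\label{thm:ci}
Assume that $\fh(Z)$ is finite-dimensional and that $Z$ satisfies the standard conjecture of Lefschetz type. Let $X\subseteq Z_\Omega$ be a $k$-generic complete intersection such that $H^n(Z)\to H^n(X)$ is not surjective. Then $N(X)$ holds.
\end{theorem}

The hypotheses on $Z$ hold for abelian varieties, for products of curves, and whenever $\fh(Z)$ is a Tate motive, as for flag varieties and toric varieties; see \cite{Kimura,Kleiman}. The hypothesis on $X$ holds once the $L_j$ are replaced by large enough powers.

\begin{example}[Projective space]\label{ex:projective}
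When $Z$ is a projective space, the restriction map is surjective only for linear subspaces and odd-dimensional quadrics, whose rational motives are Tate. Therefore {\em $N(X)$ holds for $k$-generic complete intersections of every dimension and multidegree}. These motives need not be of abelian type: this fails already for surfaces of degree at least $5$ in $\bbP^3$; see \cite[\S7]{DeligneK3}. Explicit complex examples are obtained by taking as coefficients the numbers $e^{\sqrt2},e^{\sqrt3},e^{\sqrt5},\dots$, which are algebraically independent by the Lindemann--Weierstrass theorem.
\end{example}

\begin{example}[K3 surfaces]
By Mukai \cite{Mukai}, a general polarized complex K3 surface of genus $3\leq g\leq10$ is a complete intersection in a flag variety. Hence the very general one satisfies the nilpotence conjecture.
\end{example}

\begin{theorem}\label{thm:powers}
Let $X$ be a $k$-generic complete intersection of hypersurfaces of degrees at least $d$ in a projective space, and let $b$ be the dimension of its primitive middle cohomology. Then $N(X^m)$ holds whenever $2m\leq\min(d+1,b)$. The conjecture also holds for all direct summands of finite sums of Tate twists of $\fh(X^m)$.
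\end{theorem}

\begin{example}[Lines on cubics]
The motive of the variety of lines on a smooth complex cubic hypersurface $X$ is a direct summand of a sum of Tate twists of $\fh(X^2)$; see \cite{GS,LatFano}. Taking $d=3$ and $m=2$, we obtain the nilpotence conjecture for the variety of lines on a very general cubic of any dimension $n\geq3$.
\end{example}

\subsubsection*{Vanishing motives and zero-cycles}
Suppose now that $k\subset\bbC=\Omega$ and that $\fh(Z)$ is a Tate motive. Then $\fh(X)$ is the sum of a Tate motive and of a {\em vanishing motive} $\ft(X)$, whose realization is the vanishing cohomology; see \S\ref{sub:vanishing}.

\begin{theorem}\label{thm:local}
Let $X\subseteq Z_\bbC$ be a $k$-generic complete intersection whose vanishing cohomology has a non-zero component of Hodge type $(p,q)$ with $p\neq q$. Then
$$\End(\ft(X))=\bbQ\cdot\id\oplus\,\cN(\ft(X))$$
is a local ring. In particular, $\ft(X)$ is indecomposable.
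\end{theorem}

Let $\CH_0(X)_0$ denote the rational Chow group of zero-cycles of degree zero.

\begin{corollary}\label{cor:zero}
Let $X\subseteq Z_\bbC$ be a $k$-generic complete intersection with $H^{n,0}(X)\neq0$.
\begin{itemize}
\item[(i)] Every $\Gamma\in\CH^n(X\times X)$ acts on $H^{n,0}(X)$ as a rational scalar $\lambda$, and $\Gamma_\ast-\lambda$ is nilpotent on $\CH_0(X)_0$.
\item[(ii)] Let $Y$ be any connected smooth projective complex variety and let $\Gamma\in\CH^n(Y\times X)$. If $\Gamma^\ast\colon H^{n,0}(X)\to H^{n,0}(Y)$ is non-zero, then the homomorphism $\Gamma_\ast\colon\CH_0(Y)_0\to\CH_0(X)_0$ is surjective.
\end{itemize}
\end{corollary}

Item (ii) is a converse to Mumford's theorem \cite{Mumford}. For surfaces, item (i) is Bloch's conjecture on self-correspondences \cite{Bloch}, with ``nilpotent'' in place of ``zero''.

\begin{remark}[Earlier work and method]
Voevodsky \cite{Voevodsky} and Voisin \cite{Voisin96} proved that {\em algebraically} trivial self-correspondences are nilpotent. The closest antecedent of Theorem \ref{thm:ci} is Voisin's method of spreading out cycles \cite{Voisin13,Voisin14}, developed further by Fu, Laterveer and Vial \cite{FLV} in their work on the generalized Franchetta conjecture. It controls the correspondences which are defined on the whole family, and Proposition \ref{prop:spread} below is taken from it.

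An arbitrary correspondence on a very general member is defined only after a base change. One can descend it by summing its conjugates, but this loses the correspondence: in the numerically trivial case, the sum is typically zero. We use precisely this vanishing. By the theorem of Bergman and Isaacs \cite{BI}, a $\bbQ$-algebra without unit on which a finite group acts with no non-zero invariants is nilpotent.
\end{remark}

\begin{remark}[Scope]
We do not prove that $\fh(X)$ is finite-dimensional, which would require powers of $X$ beyond the range of Theorem \ref{thm:powers}. Nor do we prove $N(X)$ for special complete intersections. Our bound for the nilpotency index of a correspondence depends on its field of definition.
\end{remark}

\subsection*{Notations}
Chow groups and motives have rational coefficients. We write $H^\ast$ for geometric $\ell$-adic cohomology, with $\ell$ invertible in the base field, and also for Betti cohomology over $\bbC$. Tate twists in cohomology are omitted.

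\section{Preliminaries}

\subsection{Chow motives}\label{sub:motives}
We use contravariant Chow motives, as in \cite[Ch.~4]{Andre}. Thus $\Hom(\fh(X),\fh(Y))=\CH^{\dim X}(X\times Y)$ and $\CH_0(X)=\Hom(\fh(X),\one)$. A {\em Tate motive} is a finite direct sum of twists $\one(i)$. The trace of $f\in\End(M)$ is the rational number
\begin{equation}\label{eq:trace}
\tr(f)=\textstyle\sum_j(-1)^j\,\mathrm{Tr}(f\,|\,H^j(M))\,.
\end{equation}
A morphism $f\colon M\to M'$ is {\em numerically trivial} if $\tr(gf)=0$ for every $g\colon M'\to M$. This agrees with numerical equivalence of cycles. Such morphisms form an ideal of the category, which contains the homologically trivial ones. If $M$ is finite-dimensional, then the ideal $\cN(M)$ is nilpotent; see \cite[Prop.~7.5]{Kimura} and \cite[Prop.~9.1.14]{AK}.

\begin{lemma}\label{lem:sums}
The motives $M$ for which $\cN(M)$ is nilpotent are stable under Tate twists, direct summands and finite direct sums.
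\end{lemma}
\begin{proof}
Only direct sums need an argument. Suppose that $\cN(M_i)^e=0$ for $1\leq i\leq r$. A matrix entry of a product of $re$ elements of $\cN(\bigoplus_iM_i)$ is a sum of compositions $M_{i_0}\to\cdots\to M_{i_{re}}$ of numerically trivial morphisms. Some index $i$ occurs at least $e+1$ times among $i_0,\dots,i_{re}$. The composition therefore has a factor in $\cN(M_i)^e$, and vanishes.
\end{proof}

\subsection{Change of base field}\label{sub:base}
Let $W$ be a smooth projective $k$-scheme and $F/k$ a field extension. The following facts are standard; see \cite[\S1]{Fulton} and \cite[Appendix to Lecture~1]{Bloch}. The map $\CH^\ast(W)\to\CH^\ast(W_F)$ is injective. It is bijective if $F/k$ is purely transcendental or purely inseparable. If $F/k$ is finite Galois, its image is the subspace of invariants. Finally, every class on $W_F$ is defined over a finitely generated subextension. Since base change and Galois conjugation respect composition of correspondences, the same statements hold for the ring homomorphism $\End(M)\to\End(M_F)$.

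\begin{lemma}\label{lem:base}
Let $M$ be a Chow motive over $k$.
\begin{itemize}
\item[(i)] Every finitely generated extension $F/k$ has a finite extension $F'$ with a finite group $G$ of $k$-automorphisms such that $\End(M_{F'})^G=\End(M)$.
\item[(ii)] For every extension $F/k$, we have $\cN(M_F)\cap\End(M)=\cN(M)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Choose a purely transcendental subextension $E/k$ with $F/E$ finite. Let $F'$ be a normal closure of $F/E$ and $G:=\mathrm{Aut}(F'/E)$. Then $F'/F'^G$ is Galois with group $G$, and $F'^G/E$ is purely inseparable. Hence
$$\End(M)=\End(M_E)=\End(M_{F'^G})=\End(M_{F'})^G\,.$$

(ii) Traces are unchanged by base change, which gives the inclusion $\subseteq$. Conversely, let $f\in\cN(M)$ and $g\in\End(M_F)$. To show that $\tr(gf)=0$, we may assume that $F/k$ is finitely generated and pass to $F'$. For $\sigma\in G$ we have $\tr(gf)=\tr(\sigma(g)f)$. Therefore $\tr(gf)=\tr(\bar gf)$, where $\bar g$ is the average of the $\sigma(g)$. By (i), $\bar g$ belongs to $\End(M)$, so this trace is zero.
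\end{proof}

\subsection{Vanishing motives}\label{sub:vanishing}
Assume that $\fh(Z)$ is a Tate motive, and let $\iota\colon X\hookrightarrow Z_\Omega$ be any smooth complete intersection of type $(L_1,\dots,L_c)$. By the weak and hard Lefschetz theorems, the intersection form is non-degenerate on $\iota^\ast H^\ast(Z)$, and the orthogonal complement is contained in $H^n(X)$. This complement is the {\em vanishing cohomology}. (It is enough to check these facts on a general member, since the smooth members form a connected family.)

Choose homogeneous cycles on $Z$ whose restrictions $a_j\in\CH^\ast(X)$ give a basis of $\iota^\ast H^\ast(Z)$. The same cycles serve for all smooth members. Their Gram matrix is rational and invertible, so there is a dual basis $a_j^\vee$ in their $\bbQ$-span. The correspondences $a_j^\vee\times a_j$ are orthogonal idempotents whose images are twists of $\one$. We put
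$$\pi:=\Delta_X-\textstyle\sum_ja_j^\vee\times a_j\,,\qquad\ft(X):=(X,\pi)\,.$$
The idempotent $\pi$ is its own transpose, and $H^\ast(\ft(X))$ is the vanishing cohomology. When $Z$ is a projective space we take $a_j=h^j$, $0\leq j\leq n$, where $h$ is the hyperplane class. In this case $\pi$ annihilates all powers of $h$ in $\CH^\ast(X)$.

\subsection{Finite groups acting on rings}
We need the following result of Bergman and Isaacs \cite{BI}; see also \cite[Ch.~1]{Montgomery}. It has no finiteness hypothesis on the ring.

\begin{theorem}[Bergman--Isaacs]\label{thm:BI}
Let a finite group $G$ act by automorphisms on an associative ring $I$, not assumed to have a unit, without additive $|G|$-torsion. If the ring $I^G$ is nilpotent, then so is $I$.
\end{theorem}

For example, if $|G|=2$ and $I^G=0$, the generator acts by $-1$. Every product of two elements is then invariant, and so $I^2=0$.

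\section{Proofs: extension of the base field}

\subsection*{Proof of Theorem \ref{thm:ascent}}
(i) Let $F'$ and $G$ be as in Lemma \ref{lem:base}(i). The group $G$ acts on $\End(M_{F'})$ by ring automorphisms which preserve the trace. It therefore acts on the $\bbQ$-algebra $I:=\cN(M_{F'})$. By Lemma \ref{lem:base},
$$I^G=\cN(M_{F'})\cap\End(M)=\cN(M)\,.$$
This ring is nilpotent by assumption, so $I$ is nilpotent by Theorem \ref{thm:BI}. By Lemma \ref{lem:base}(ii), applied to $F'/F$, the ideal $\cN(M_F)$ is a subring of $I$. Hence it is nilpotent too.

(ii) By Lemma \ref{lem:sums}, we may replace $M$ by a finite sum of its Tate twists. Then $M'$ is a direct summand of $M_\Omega$, and $\cN(M')$ is a subring of $\cN(M_\Omega)$. An element $f\in\cN(M_\Omega)$ is defined over a finitely generated subextension $F$. It belongs to $\cN(M_F)$ by Lemma \ref{lem:base}(ii), and is nilpotent by (i).\qed

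\section{Proofs: complete intersections}\label{sec:ci}

Let $K$ be the function field of the affine space $V$. In this section, $\iota\colon X\hookrightarrow Z_K$ denotes the zero locus of the tautological section. Every $k$-generic complete intersection is a base change of $X$ along an embedding $K\hookrightarrow\Omega$. By Theorem \ref{thm:ascent}, it therefore suffices to prove that the relevant ideals are nilpotent over $K$.

We first recall the description of the cycles defined over $K$; compare \cite{Voisin13,FLV}. For a partition $J$ of $\{1,\dots,r\}$ into $|J|$ blocks, let $\delta_J\colon X^{|J|}\to X^r$ be the corresponding diagonal embedding.

\begin{proposition}\label{prop:spread}
Assume that any $r$ distinct points of $Z$ impose independent conditions on each $H^0(Z,L_j)$. Then $\CH^\ast(X^r)$ is spanned by the classes $\delta_{J\ast}(\gamma|_{X^{|J|}})$, where $J$ is a partition and $\gamma\in\CH^\ast(Z^{|J|})$.
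\end{proposition}
\begin{proof}
Let $U_Z\subseteq Z^r$ and $U_X\subseteq X^r$ be the open sets of tuples of distinct points. By assumption,
$$W:=\{(z_1,\dots,z_r,s)\in U_Z\times V\mid s(z_1)=\cdots=s(z_r)=0\}$$
is a vector bundle over $U_Z$. The generic fiber of $W\to V$ is $U_X$. Hence the pull-backs
$$\CH^\ast(Z^r)\longrightarrow\CH^\ast(U_Z)\longrightarrow\CH^\ast(W)\longrightarrow\CH^\ast(U_X)$$
are all surjective. By the localization sequence, every class on $X^r$ is the sum of a class restricted from $Z^r$ and of classes supported on the diagonals $\{x_i=x_j\}\simeq X^{r-1}$. We conclude by induction on $r$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:ci}}
Since the $L_j$ are very ample, Proposition \ref{prop:spread} applies with $r=2$. Every $f\in\End(\fh(X))$ is thus of the form $\lambda\Delta_X+(\iota\times\iota)^\ast\gamma$, with $\lambda\in\bbQ$ and $\gamma\in\CH^n(Z\times Z)$. Equivalently,
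\begin{equation}\label{eq:form}
f=\lambda\cdot\id+\,\iota^\ast\circ g\,,\qquad g:=(\iota\times\id)^\ast\gamma\colon\fh(X)\longrightarrow\fh(Z_K)\,.
\end{equation}

We claim that $\lambda=0$ if $f$ is numerically trivial. The standard conjecture of Lefschetz type does not depend on the polarization, passes to smooth hyperplane sections, and implies that the K\"unneth projectors are algebraic; see \cite[\S4]{Kleiman}. Hence the projector onto $H^n(X)$ is induced by a cycle over $\overline K$. By Lemma \ref{lem:base}(ii) and \eqref{eq:trace}, all positive powers of $f$ have trace zero on $H^n(X)$, so $f$ acts nilpotently on $H^n(X)$. On the other hand, \eqref{eq:form} shows that $f$ preserves $\iota^\ast H^n(Z)$ and acts as $\lambda$ on the non-zero quotient $H^n(X)/\iota^\ast H^n(Z)$. This proves the claim.

As $\fh(Z_K)$ is finite-dimensional, we have $\cN(\fh(Z_K))^e=0$ for some $e$. Let $f_1,\dots,f_{2e+1}\in\cN(\fh(X))$ and write $f_i=\iota^\ast g_i$. Then
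$$f_1\cdots f_{2e+1}=\iota^\ast\,(g_1f_2\iota^\ast)(g_3f_4\iota^\ast)\cdots(g_{2e-1}f_{2e}\iota^\ast)\,g_{2e+1}\,.$$
Each of the $e$ factors in parentheses lies in $\cN(\fh(Z_K))$. Therefore $\cN(\fh(X))^{2e+1}=0$, and Theorem \ref{thm:ascent} applies.\qed

\subsection*{Proof of Theorem \ref{thm:powers}}
Write $\ft:=\ft(X)$. The motive $\fh(X^m)$ is a sum of Tate twists of the motives $\ft^{\otimes j}$ with $0\leq j\leq m$. By Lemma \ref{lem:sums} and Theorem \ref{thm:ascent}, it suffices to show that $\cN(\ft^{\otimes j})=0$ for $1\leq j\leq m$.

Since $\pi$ is its own transpose, $\End(\ft^{\otimes j})$ is the image of $\pi^{\otimes2j}$ acting on $\CH^{nj}(X^{2j})$. Any $d+1$ distinct points impose independent conditions on forms of degree at least $d$, so Proposition \ref{prop:spread} applies with $r=2j$. Thus $\CH^\ast(X^{2j})$ is spanned by the classes
\begin{equation}\label{eq:classes}
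\delta_{J\ast}(h^{e_1}\times\cdots\times h^{e_{|J|}})\,,\qquad\text{of codimension }n(2j-|J|)+\textstyle\sum_ie_i\,.
\end{equation}
If $J$ has a block with one element, then $\pi^{\otimes2j}$ annihilates \eqref{eq:classes}, because $\pi$ annihilates the powers of $h$. Otherwise $|J|\leq j$, and the codimension equals $nj$ only if all blocks have two elements and all $e_i$ vanish. Consequently, $\End(\ft^{\otimes j})$ is spanned by the elements $c_J:=(\pi^{\otimes2j})_\ast\delta_{J\ast}(1)$, where $J$ runs over the partitions into pairs.

Let $H:=H^n(\ft)\otimes\overline{\bbQ}_\ell$, and let $S$ be the orthogonal or symplectic group of its intersection form. Up to sign, the class of $c_J$ in $H^{\otimes2j}$ is the product of $j$ copies of the dual form, placed according to $J$. These tensors span $(H^{\otimes2j})^S=\End_S(H^{\otimes j})$, by the first fundamental theorem of invariant theory \cite[\S5.3]{GW}.

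They are also linearly independent. Indeed, since $2j\leq b$, there are $j$ mutually orthogonal hyperbolic pairs in $H$. Placing them along the blocks of $J$ gives a tensor whose pairing with the class of $c_{J'}$ is non-zero exactly when $J'=J$. We obtain an isomorphism
$$\End(\ft^{\otimes j})\otimes_\bbQ\overline{\bbQ}_\ell\simeq\End_S(H^{\otimes j})\,.$$
The right-hand side is a semisimple algebra acting faithfully on $H^{\otimes j}$, so its trace form is non-degenerate. By \eqref{eq:trace}, this form is $(-1)^{nj}\tr(gf)$. Hence $\cN(\ft^{\otimes j})=0$.\qed

\section{Proofs: vanishing motives and zero-cycles}

In this section $X\subseteq Z_\bbC$ is $k$-generic, $\ft:=\ft(X)$ and $H:=H^n(\ft)$. Let $V^\circ\subseteq V$ be the open set which parametrizes smooth complete intersections. The next lemma is a well-known consequence of Deligne's work on Lefschetz pencils.

\begin{lemma}\label{lem:monodromy}
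If $H^{p,q}\neq0$ for some $p\neq q$, then every subgroup of finite index of $\pi_1(V^\circ(\bbC))$ acts absolutely irreducibly on $H$.
\end{lemma}
\begin{proof}
Let $X'$ be the smooth $(n+1)$-fold cut out by the first $c-1$ equations. Since $H^n(Z)\simeq H^n(X')$, the space $H$ is the vanishing cohomology of a Lefschetz pencil on $X'$. The monodromy group $\Pi$ of the pencil acts absolutely irreducibly on $H$. It is Zariski dense in $\mathrm{Sp}(H)$ if $n$ is odd, and either finite or Zariski dense in $\mathrm{O}(H)$ if $n$ is even; see \cite[\S5]{WeilI} and \cite[\S4.4]{WeilII}. This settles the odd case.

Let $n$ be even. If $\Pi$ were finite, the Hodge decomposition would be locally constant along the pencil, by the theorem of the fixed part. It would then be $\Pi$-invariant. This contradicts irreducibility, since $H^{p,q}$ and $H^{q,p}$ are both non-zero. If $\dim H=2$, then the form on $H$ is definite by the Hodge--Riemann relations, and $\Pi$ is finite because it preserves a lattice. Hence $\dim H\geq3$, and the Zariski closure of any subgroup of finite index of $\Pi$ contains $\mathrm{SO}(H)$, which acts absolutely irreducibly.
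\end{proof}

\subsection*{Proof of Theorem \ref{thm:local}}
An element $f\in\End(\ft)$ is defined over a finitely generated extension $F\subset\bbC$ of $K=k(V)$. Its action on $H\otimes\bbQ_\ell$ commutes with $\Gal(\overline F/F)$, whose image in $\Gal(\overline K/K)$ is open. The latter group surjects onto the \'etale fundamental group of $V^\circ$, which is the profinite completion of $\pi_1(V^\circ(\bbC))$. By Lemma \ref{lem:monodromy}, $f$ acts on $H$ as a scalar $\lambda$, necessarily rational.

It follows that $f-\lambda\cdot\id$ is homologically trivial, and so belongs to $\cN(\ft)$. This ideal consists of nilpotent elements by Theorem \ref{thm:ci}, and $\ft\neq0$. Hence $\End(\ft)$ is local with residue field $\bbQ$.\qed

\subsection*{Proof of Corollary \ref{cor:zero}}
The cohomology of $Z$ is algebraic, so $H^{n,0}(X)\subseteq H\otimes\bbC$ and Theorem \ref{thm:local} applies. Write $\fh(X)=T\oplus\ft$ with $T$ a Tate motive. The degree identifies $\Hom(T,\one)$ with $\bbQ$, and $\Hom(\one,\ft)=0$. Hence $\CH_0(X)_0=\Hom(\ft,\one)$.

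(i) The actions of $\Gamma$ on $H^{n,0}(X)$ and on $\CH_0(X)_0$ are both given by $\pi\Gamma\pi\in\End(\ft)$. This element is the sum of a scalar and of a nilpotent element which acts trivially on $H$.

(ii) View $\Gamma$ as a morphism $\fh(X)\to\fh(Y)$, so that $\Gamma_\ast(y)=y\circ\Gamma$. Choose $\omega\in H^{n,0}(X)$ with $\Gamma^\ast\omega\neq0$. In particular, $m:=\dim Y\geq n$. Let $\eta$ be an ample class on $Y$, and let $\Gamma'\colon\fh(Y)\to\fh(X)$ be multiplication by $\eta^{m-n}$ followed by the transpose of $\Gamma$. Then
$$\int_X(\Gamma'\Gamma)(\omega)\wedge\overline\omega=\pm\int_Y\eta^{m-n}\wedge\Gamma^\ast\omega\wedge\overline{\Gamma^\ast\omega}\neq0\,.$$
Thus $\pi\Gamma'\Gamma\pi$ acts on $H$ as a non-zero scalar, and is invertible in $\End(\ft)$. Therefore the restriction of $\Gamma$ to $\ft$ has a left inverse $\rho\colon\fh(Y)\to\ft$.

Given $z\in\Hom(\ft,\one)$, put $y:=z\circ\rho\in\CH_0(Y)$. Since $\Hom(\one,\ft)=0$, the cycle $y$ has degree zero, and hence so does $\Gamma_\ast(y)$. The restriction of $\Gamma_\ast(y)=z\rho\Gamma$ to $\ft$ is $z$. Hence $\Gamma_\ast(y)=z$.\qed

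\section{Orlov's conjecture for complete intersections}\label{sec:orlov}

We now work over $\bbC$. A {\em Fourier--Mukai partner} of a smooth projective variety $X$ is a smooth projective variety $Y$ with a $\bbC$-linear exact equivalence $D^b(X)\simeq D^b(Y)$. Orlov \cite[Conj.~1]{Orlov} conjectured that $\fh(X)\simeq\fh(Y)$ for every such $Y$.

\begin{remark}[Known cases]\label{rk:known}
\begin{itemize}
\item[(i)] If $\omega_X$ or its inverse is ample \cite{BO}, or if $X$ is a curve \cite[Cor.~5.46]{HuyFM}, then $Y\simeq X$.
\item[(ii)] Huybrechts \cite{HuyK3} proved the conjecture for K3 surfaces.
\item[(iii)] Laterveer \cite{LatIMOU,LatPG} verified it for several explicit pairs of Calabi--Yau threefolds.
\item[(iv)] Maulik, Shen and Yin \cite{MSY} proved its analogue for homological motives for hyper-K\"ahler varieties of $K3^{[n]}$-type. Abuaf \cite{Abuaf} treats homological motives of stably holomorphically symplectic varieties, and lifts his isomorphisms to Chow motives assuming the nilpotence conjecture.
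\end{itemize}
\end{remark}

In the next theorem $X$ is {\em not} assumed to be general, and $Y$ is arbitrary.

\begin{theorem}\label{thm:orlov}
Let $Z$ be a connected smooth projective variety whose motive is Tate, and $X\subseteq Z$ a smooth complete intersection of very ample divisors, of dimension $n\geq3$ and with trivial canonical bundle. For every Fourier--Mukai partner $Y$ of $X$, there is a Tate motive $T'$ such that
\begin{equation}\label{eq:partner}
\fh(Y)\simeq\ft(X)\oplus T'\,.
\end{equation}
Moreover, $\fh(Y)\simeq\fh(X)$ in each of the following cases:
\begin{itemize}
\item[(i)] $b_{2p}(Z)=1$ for all $0\leq2p<n$;
\item[(ii)] $n\leq6$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:orlov}
Orlov's conjecture holds for every smooth complete intersection of positive dimension in a complex projective space.
\end{corollary}
\begin{proof}
The canonical bundle is ample, anti-ample or trivial. Remark \ref{rk:known}(i)--(ii) covers all cases except that of a trivial canonical bundle in dimension at least $3$, which is Theorem \ref{thm:orlov}(i).
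\end{proof}

We use the following facts from \cite[\S4.1 and \S5.2]{HuyFM}. The variety $Y$ is connected of dimension $n$, and has trivial canonical bundle. The equivalence induces an isomorphism $\Phi\colon H^\ast(X,\bbQ)\simeq H^\ast(Y,\bbQ)$. It preserves parity, each of the spaces $\bigoplus_{p-q=i}H^{p,q}$, and the Mukai pairing. Since $c_1=0$, this pairing is
$$\langle v,w\rangle=\int v^\vee\cdot w\,,\qquad v^\vee:=(\sqrt{-1})^jv\quad\text{for }v\in H^j\,.$$

\begin{lemma}\label{lem:h2}
We have $H^2(Y,\cO_Y)=0$ and $H^0(Y,\wedge^2T_Y)=0$.
\end{lemma}
\begin{proof}
By Serre duality and Hodge symmetry, both spaces have dimension $h^{n-2,0}(Y)$. Let $v\in H^{n-2,0}(Y)$. For degree reasons, $\langle v,\overline v\rangle=0$. Hence $w:=\Phi^{-1}(v)$ satisfies $\langle w,\overline w\rangle=0$. Outside degree $n$, the cohomology of $X$ is algebraic. As $n\geq3$, this gives $H^{n-2,0}(X)=H^{n,2}(X)=0$. It follows that $w$ lies in $H^{n-1,1}(X)$ and is primitive. The Hodge--Riemann relations now force $w=0$.
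\end{proof}

\subsection*{Proof of Theorem \ref{thm:orlov}}
We first move $X$ to a generic position. Let $k\subset\bbC$ be a countable algebraically closed field over which $Z$, the $L_j$, the cycles of \S\ref{sub:vanishing} and a Tate decomposition of $\fh(Z)$ are defined. Let $s_0\in V\otimes_k\bbC$ be the section which defines $X$, and let $s_1\in V\otimes_k\bbC$ be a $k$-generic section. The zero locus $\cX$ of $s_0+us_1$ is smooth and projective over $\bbC[[u]]$.

Let $\Omega$ be an algebraic closure of $\bbC((u))$. The variety $\cX_\Omega$ is $k$-generic: if a non-zero polynomial over $k$ vanished at $s_0+us_1$, its homogeneous part of top degree would vanish at $s_1$. We fix a $k$-isomorphism $\Omega\simeq\bbC$, through which Theorem \ref{thm:local} applies to $\ft:=\ft(\cX_\Omega)$.

By Lemma \ref{lem:h2} and Proposition \ref{prop:deform} below, $Y$ is the special fiber of a smooth projective $\bbC[[u]]$-scheme $\cY$ such that $\cY_\Omega$ is a Fourier--Mukai partner of $\cX_\Omega$. By the Grothendieck--Riemann--Roch theorem, the Mukai vectors of the kernels of the equivalence and of its inverse are mutually inverse correspondences of mixed degree. Taking homogeneous components, we see that $\fh(\cY_\Omega)$ is a direct summand of $\bigoplus_{i=-n}^n\fh(\cX_\Omega)(i)$; compare \cite{Orlov}. This last motive is a sum of Tate twists of $\one$ and of $\ft$, whose endomorphism rings are local. The Krull--Schmidt theorem therefore gives
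$$\fh(\cY_\Omega)\simeq\textstyle\bigoplus_i\ft(i)^{\oplus m_i}\oplus T'$$
with $T'$ a Tate motive. The realization of $\ft(i)$ has a one-dimensional component of Hodge type $(n-i,-i)$. On a variety of dimension $n$, this type occurs only for $i=0$. Hence $m_i=0$ for $i\neq0$, and $m_0=h^{n,0}(\cY_\Omega)=1$.

The isomorphism $\fh(\cY_\Omega)\simeq\ft\oplus T'$ and its inverse are defined over $\bbC((u^{1/e}))$ for some $e$. Specialization of cycles respects composition of correspondences \cite[\S20.3]{Fulton}, and it sends the idempotent $\pi$ of $\cX_\Omega$ to that of $X$. This proves \eqref{eq:partner}.

It remains to compare $T'$ with the Tate part of $\fh(X)$. By \eqref{eq:partner}, we have $h^{p,q}(X)=h^{p,q}(Y)$ for $p\neq q$, and it suffices to show that the integers $d_p:=h^{p,p}(Y)-h^{p,p}(X)$ vanish. We have $d_0=0$ and $d_p=d_{n-p}$. Since $\Phi$ preserves parity, $X$ and $Y$ have the same Euler number $c_n$. The formula of Libgober and Wood \cite{LW},
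$$\textstyle\sum_{p,q}(-1)^{p+q}\left(p-\frac n2\right)^2h^{p,q}=\frac n{12}\,c_n+\frac16\,c_1c_{n-1}\,,$$
thus has the same right-hand side for $X$ and $Y$. We obtain
\begin{equation}\label{eq:linear}
\textstyle\sum_pd_p=0\qquad\text{and}\qquad\sum_p\left(p-\frac n2\right)^2d_p=0\,.
\end{equation}

In case (i), $h^{p,p}(X)=1$, and hence $d_p\geq0$, whenever $p\neq n/2$. The second equation gives $d_p=0$ for these $p$. When $n$ is even, the first then gives $d_{n/2}=0$.

Consider case (ii). For $n=3$ and $n=4$, the second equation gives $d_1=0$, and the first finishes the proof. For $n=5$, the equations read $d_1+d_2=0$ and $9d_1+d_2=0$, so $d_1=d_2=0$. For $n=6$, they read $2d_1+2d_2+d_3=0$ and $4d_1+d_2=0$, and we need one more relation. The Mukai pairing on even cohomology is the sum of a hyperbolic form and of the negative of the intersection form on $H^6$. Hence $X$ and $Y$ have the same signature. By the Hodge index theorem the signature is $\sum_{p,q}(-1)^ph^{p,q}$, so $-2d_1+2d_2-d_3=0$. These three equations have only the zero solution.\qed

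\appendix

\section{Deformation of Fourier--Mukai partners}

The following proposition is a standard application of the deformation theory of kernels developed in \cite{Toda,HMS,HT}. See Morimura \cite{Morimura} for the case of strict Calabi--Yau manifolds. We give the argument under the hypotheses available in \S\ref{sec:orlov}.

\begin{proposition}\label{prop:deform}
Let $\cX$ be a smooth projective scheme over $R:=\bbC[[u]]$ with special fiber $X$. Let $Y$ be a Fourier--Mukai partner of $X$ with trivial canonical bundle and with $H^2(Y,\cO_Y)=H^0(Y,\wedge^2T_Y)=0$. Then $Y$ is the special fiber of a smooth projective $R$-scheme $\cY$ whose geometric generic fiber is a Fourier--Mukai partner of that of $\cX$.
\end{proposition}
\begin{proof}
Let $P$ be the kernel of the equivalence. Contraction with the $Y$-component of the Atiyah class of $P$ defines a map $\alpha\colon H^1(Y,T_Y)\to\Ext^2(P,P)$. This component is the convolution of $P$ with the universal Atiyah class $\cO_\Delta\to\Delta_\ast\Omega^1_Y[1]$. Hence, up to sign, $\alpha$ is the composition
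$$H^1(Y,T_Y)\longrightarrow\Ext^2_{Y\times Y}(\cO_\Delta,\cO_\Delta)\longrightarrow\Ext^2_{X\times Y}(P,P)$$
of the Hochschild--Kostant--Rosenberg inclusion and of convolution with $P$; see \cite{Toda}. The first map is bijective by the assumptions on $Y$. The second is bijective because convolution with $P$ is an equivalence. Thus $\alpha$ is bijective.

Put $R_m:=R/(u^{m+1})$ and $X_m:=\cX\otimes_RR_m$. Suppose that we have constructed a deformation $Y_m$ of $Y$ over $R_m$, and a perfect complex $P_m$ on $X_m\times_{R_m}Y_m$ which extends $P$. By the Bogomolov--Tian--Todorov theorem (see \cite{Ran}), $Y_m$ has a lift $Y_{m+1}$ to $R_{m+1}$. The lifts form a torsor under $H^1(Y,T_Y)$.

By \cite{HT}, $P_m$ extends to a perfect complex on $X_{m+1}\times_{R_{m+1}}Y_{m+1}$ if and only if a certain class in $\Ext^2(P,P)$ vanishes. This class is the product of the truncated Atiyah class of $P_m$ and the truncated Kodaira--Spencer class of the thickening. Translating $Y_{m+1}$ by $\xi\in H^1(Y,T_Y)$ therefore changes it by $\pm\alpha(\xi)$. Since $\alpha$ is surjective, we can choose $Y_{m+1}$ so that $P_m$ extends.

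We obtain a compatible system $(Y_m,P_m)_{m\geq0}$. Since $H^2(Y,\cO_Y)=0$, an ample line bundle on $Y$ lifts compatibly to all the $Y_m$. Hence the $Y_m$ are the reductions of a smooth projective $R$-scheme $\cY$. By \cite[Prop.~3.6.1]{Lieblich}, the $P_m$ are the reductions of a perfect complex $\cP$ on $\cX\times_R\cY$.

The unit and counit of the adjunction defined by $\cP$ are induced by morphisms of kernels, compatible with base change. Their cones are perfect complexes on the proper $R$-schemes $\cX\times_R\cX$ and $\cY\times_R\cY$. They vanish on the special fibers, and hence everywhere. So $\cP$ induces an equivalence on every geometric fiber.
\end{proof}

\end{document}
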